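\documentclass{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{exa}[equation]{Example}
\newtheorem{rem}[equation]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\CP}{\mathbb{C}P^\infty}
\newcommand{\map}{\operatorname{map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\hoc}{\operatorname*{hocolim}}

\begin{document}

\title[Subspace arrangements and undecidability]
{On Steenrod's realisation problem;\\ subspace arrangements and undecidability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Steenrod asked which graded commutative rings are the cohomology rings of spaces. Davis and Januszkiewicz showed that every Stanley-Reisner algebra is one, and these algebras are the rings of polynomial functions on unions of coordinate subspaces. We consider the same question for arbitrary unions of linear subspaces of $\F_2^n$, with generators in degree $1$, and prove that no algorithm can answer it. We deduce that Steenrod's problem is undecidable for finitely presented graded rings, with either integral or mod~$2$ coefficients. In the mod~$2$ case it remains undecidable for simply connected spaces. The proof uses a colimit of Davis-Januszkiewicz type to store a finite diagram of spaces in a single cohomology ring, and Lannes's $T$-functor to recover a diagram of groups from any space with that ring.
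\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Since Steenrod's survey \cite{st}, the problem of recognising cohomology rings among graded commutative rings has been a standing concern of homotopy theory. Over the rationals, every simply connected algebra of finite type occurs \cite{qu:rht}. Over $\Z$ and $\F_p$, the case of polynomial algebras alone took almost fifty years, and was completed by Notbohm \cite{no} and by Andersen and Grodal \cite{angr}. For general algebras there are obstruction theories \cite{bl,birast}, which involve infinitely many successive obstructions. Our aim is to show that no finite procedure can replace them, even for a class of algebras very close to those of toric topology.

We write $\F$ for the field of two elements. An \emph{arrangement} in a finite-dimensional $\F$-vector space $V$ is a nonempty set $\A$ of linear subspaces. Its \emph{coordinate algebra} is
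\begin{equation}\label{coord}
\F[\A]=\operatorname{im}\Big(S(V^*)\longrightarrow\prod_{A\in\A}S(A^*)\Big),
\end{equation}
where $S$ denotes the symmetric algebra and linear forms have degree $1$. A space \emph{realises} a graded algebra if its cohomology is isomorphic to that algebra. The algebras \eqref{coord} have no nilpotent elements, and each carries a unique unstable action of the Steenrod algebra. Primary operations therefore never obstruct their realisation.

When $\A$ consists of coordinate subspaces, $\F[\A]$ is the Stanley-Reisner algebra of a simplicial complex. Davis and Januszkiewicz \cite{daja} realised all such algebras, both over $\F$ and, with generators of degree $2$, over $\Z$. Buchstaber and Panov \cite{bupa} described the realisations as unions of products of classifying spaces. Notbohm and Ray \cite{nora1,nora2} studied these unions as homotopy colimits, proved their formality, and asked how much of the underlying diagram is forced on an arbitrary space with the same cohomology. We ask that question for a wider class of colimits, and find that enough is forced to simulate a Turing machine.

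Our main result is Theorem \ref{main}: \emph{there is no algorithm which decides, given an arrangement $\A$, whether $\F[\A]$ is the mod~$2$ cohomology algebra of a space}. Consequently Steenrod's problem is undecidable for finitely presented $\F$-algebras, whether or not the Steenrod operations are prescribed. Theorem \ref{integral} gives the same conclusion for integral cohomology rings, and Theorem \ref{simply} gives it for the mod~$2$ cohomology of simply connected spaces.

Other undecidable problems in simply connected homotopy theory were found by Anick \cite{an} and by \v{C}adek et al.\ \cite{ca}, and Stanley and Takeda \cite{stta} have related Steenrod's problem to graph colouring. We know of no earlier undecidability theorem for the realisation of rings. Several of our tools are borrowed. The recovery of diagrams through spaces of maps from elementary abelian groups follows Dwyer and Wilkerson \cite{dwwi}, and Notbohm and Ray \cite{nora2}. The group theory adapts Mihailova's fibre product \cite{mi}. The use of the Mermin-Peres magic square \cite{me} to express conjugation by means of commuting involutions is due to Slofstra \cite{sl}.

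The sections are arranged as follows.

In Section \ref{ba} we collect what we need about profinite spaces, the $T$-functor and pro-$2$ groups. In Section \ref{pa} we associate a single arrangement to a diagram of arrangements, and compare the realisations of the two. Section \ref{wo} constructs an unsolvable membership problem in a right-angled Coxeter group, whose negative instances are detected by finite $2$-groups. In Section \ref{mo} we express this problem as a diagram of arrangements and prove the main theorem. Section \ref{in} treats integral coefficients and simply connected spaces.

\section{Background}\label{ba}

We first fix notation and state the results that we quote. Cohomology has coefficients in $\F$ unless we say otherwise. We write $B$ for $BC_2=\mathbb{R}P^\infty$, and identify $H^*(BV)$ with $S(V^*)$. For arrangements in the same space, $\A\le\A'$ means that every member of $\A$ lies in a member of $\A'$; in that case $\F[\A]$ is a quotient of $\F[\A']$.

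We do not wish to impose any hypotheses on a realising space, so we shall pass to its profinite completion. A \emph{$2$-profinite space} $X$ is a cofiltered system of spaces $X_\alpha$, each having finitely many components and finitely many nonzero homotopy groups, all of which are finite $2$-groups. Its cohomology is the colimit of the $H^*(X_\alpha)$. Every space has a $2$-profinite completion with the same cohomology \cite{mo}. If $X$ is pointed and connected, then $\pi_1X$ is a pro-$2$ group, and
\begin{equation}\label{hopf}
H^d(\pi_1X)\longrightarrow H^d(X)
\end{equation}
is bijective for $d=1$ and injective for $d=2$. The cohomology of a pro-$2$ group is always continuous cohomology.

For an elementary abelian $2$-group $W$, the function space $\map(BW,X)$ is formed levelwise. Lannes's functor $T_W$ is exact and preserves tensor products, and it computes the cohomology of this space.

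\begin{thm}[Lannes \cite{la}, Morel \cite{mo}]\label{lannes}
For every $2$-profinite space $X$, evaluation induces an isomorphism $T_WH^*(X)\cong H^*(\map(BW,X))$. In particular, homotopy classes of maps $BW\to X$ correspond bijectively to morphisms $H^*(X)\to H^*(BW)$ of unstable algebras.
\end{thm}

We write $T_W(H;f)$ for the component of $T_WH$ belonging to a morphism $f\colon H\to H^*(BW)$. It receives a natural map from $H$, which corresponds to evaluation at the basepoint of $BW$.

\begin{lem}\label{central}
Let $\A$ be an arrangement in $V$, let $f\colon W\to V$ be linear, and suppose that the set $\A_f$ of members containing $f(W)$ is nonempty. Then the natural map $\F[\A]\to T_W(\F[\A];f^*)$ may be identified with the projection $\F[\A]\to\F[\A_f]$.
\end{lem}
\begin{proof}
We apply $T_W$ to $S(V^*)\twoheadrightarrow\F[\A]\hookrightarrow\prod_AS(A^*)$, and multiply by the idempotent of $T_WS(V^*)$ belonging to $f$. Since $\map(BW,BA)\simeq\Hom(W,A)\times BA$, exactness gives
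\[
S(V^*)\twoheadrightarrow T_W(\F[\A];f^*)\hookrightarrow\prod_{A\in\A_f}S(A^*).\qedhere
\]
\end{proof}

We shall use Stallings's criterion in the following form: a homomorphism of pro-$2$ groups which is bijective on $H^1$ and injective on $H^2$ is an isomorphism. Indeed, it is surjective by the Frattini argument, and the five-term exact sequence shows that its kernel has no nonzero invariant homomorphism to $\F$.

A quadratic form $q\in S^2(U^*)=H^2(U)$ classifies a central extension $E_q$ of $U$ by $C_2=\langle\varepsilon\rangle$. If $g\in E_q$ has image $\bar g\in U$, then $g^2=\varepsilon^{q(\bar g)}$; in particular $g^4=1$. A homomorphism $G\to U$ lifts to $E_q$ exactly when $q$ pulls back to zero in $H^2(G)$.

\begin{defn}\label{type}
Let $\A$ be an arrangement in $U$. A pro-$2$ group $G$, equipped with a homomorphism $G\to U$, has \emph{type $\A$} if $S^d(U^*)\to H^d(G)$ induces an isomorphism $\F[\A]^d\cong H^d(G)$ for $d=1,2$.
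\end{defn}

In this situation the image of $G$ is the span of $\A$, and the kernel of $G\to U$ is the Frattini subgroup. Stallings's criterion gives the next statement at once.

\begin{lem}\label{sametype}
A homomorphism over $U$ between groups of the same type is an isomorphism. In particular, a group of type $\{A\}$ maps isomorphically onto $A$.\qed
\end{lem}

\section{Patterns and colimits}\label{pa}

In this section we replace a diagram of arrangements by one larger arrangement. We show that realisations of the diagram give realisations of its coordinate algebra, and prove a converse for fundamental groups.

\begin{defn}\label{pattern}
A \emph{pattern} in $U$ consists of a finite poset $P$, which is not a chain, and arrangements $\A_i$ in $U$ for $i\in P$, such that $\A_i\le\A_j$ whenever $i\le j$.
\end{defn}

We extend a pattern to all subsets $\tau\subseteq P$ by setting
\begin{equation}\label{extend}
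\A_\tau=\begin{cases}\{0\}&\text{if $\tau$ is empty,}\\
\A_{\max\tau}&\text{if $\tau$ is a nonempty chain,}\\
\{U\}&\text{otherwise.}\end{cases}
\end{equation}
Then $\tau\subseteq\tau'$ implies $\A_\tau\le\A_{\tau'}$. We write $\sigma^c=P\setminus\sigma$, and define the \emph{total arrangement} in $V=U\oplus\F^P$ by
\[
\T=\{\,A\oplus\F^\sigma:\ \sigma\subseteq P,\ A\in\A_{\sigma^c}\,\}.
\]
An element of $S(V^*)$ is a sum $\sum_vf_vv$, where $v$ ranges over the monomials in the coordinates of $\F^P$, and $f_v\in S(U^*)$. It restricts to zero on $A\oplus\F^\sigma$ exactly when $f_v|_A=0$ for every $v$ whose support lies in $\sigma$. Hence
\begin{equation}\label{total}
\F[\T]=\bigoplus_v\F[\A_{(\operatorname{supp}v)^c}]\,v.
\end{equation}

\begin{prop}\label{build}
Let $D$ be a $P$-diagram of pointed CW-complexes of finite type over $BU$, such that each $D(i)\to BU$ induces an isomorphism $\F[\A_i]\cong H^*(D(i))$. Then $\F[\T]$ is realised by a CW-complex $X$ of finite type, and $2\widetilde H^*(X;\Z)=0$.
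\end{prop}
\begin{proof}
We define $D(\tau)$ to be a point, $D(\max\tau)$ or $BU$ in the three cases of \eqref{extend}, and put
\[
X=\hoc_{(\tau,\sigma)}\;D(\tau)\times B^\sigma.
\]
Here $(\tau,\sigma)$ ranges over pairs of disjoint subsets of $P$, ordered by inclusion. There is a natural map $X\to BU\times B^P=BV$.

Let $C$ be the reduced integral cellular chain complex of $B$. The chains on $B^\sigma$ split as $\bigoplus_{\rho\subseteq\sigma}C^{\otimes\rho}$, naturally in $\sigma$. The summand of our diagram indexed by $\rho$ vanishes unless $\sigma\supseteq\rho$. The pairs with $\sigma\supseteq\rho$ form an upward closed subposet, so we may take the homotopy colimit over these alone. The projection $(\tau,\sigma)\mapsto\tau$ from this subposet to the subsets of $\rho^c$ has the left adjoint $\tau\mapsto(\tau,\rho)$, and is therefore cofinal. Thus
\[
C_*(X)\simeq\bigoplus_{\rho\subseteq P}C_*(D(\rho^c))\otimes C^{\otimes\rho},
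\]
compatibly with the splitting $C_*(BV)\simeq\bigoplus_\rho C_*(BU)\otimes C^{\otimes\rho}$. Comparison with \eqref{total} shows that $S(V^*)\to H^*(X)$ induces an isomorphism from $\F[\T]$. Finally, multiplication by $2$ is null-homotopic on $C$, and the summand with $\rho=\varnothing$ is $C_*(BU)$. So $2\widetilde H^*(X;\Z)=0$.
\end{proof}

For the converse, the subspaces $\F^\sigma$ serve to locate the pieces $D(\tau)$ inside an arbitrary realisation. The largest of them supplies a common basepoint. This is why we obtain a strictly commutative diagram of groups, and not merely one that commutes up to conjugacy.

\begin{thm}\label{recover}
If a $2$-profinite space realises $\F[\T]$, then there is a $P$-diagram of pro-$2$ groups $G_i$ over $U$, in which each $G_i$ has type $\A_i$.
\end{thm}
\begin{proof}
Let $H^*(X)\cong\F[\T]$. The isomorphism respects Steenrod operations, because the algebra is generated in degree $1$. For $\tau\subseteq P$, let $X_\tau$ be the component of $\map(B\F^{\tau^c},X)$ belonging to the inclusion $\F^{\tau^c}\subseteq V$. Restriction of maps makes $X_\tau$ a covariant functor of $\tau$. By Theorem \ref{lannes} and Lemma \ref{central}, we have $H^*(X_\tau)=\F[\T_\tau]$ as a quotient of $S(V^*)$, where
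\[
\T_\tau=\{\,A\oplus\F^\sigma:\ \sigma\supseteq\tau^c,\ A\in\A_{\sigma^c}\,\}.
\]
In particular $\T_\varnothing=\{\F^P\}$, and we choose a map $\iota\colon B\F^P\to X_\varnothing$ inducing the identity in cohomology. It points every $X_\tau$. Let $\varPi_\tau=\pi_1X_\tau$, let $N_\tau$ be the closed normal subgroup generated by $\iota_*\F^P$, and put $G_\tau=\varPi_\tau/N_\tau$. The classes of $U^*\subseteq H^1(X)$ vanish on $\F^P$, so the $G_\tau$ form a diagram of groups over $U$.

We claim that $G_\tau$ has type $\A_\tau$. An invariant homomorphism $N_\tau\to\F$ is determined by its restriction to $\F^P$, and $H^1(\varPi_\tau)\to H^1(\F^P)$ is onto. So $H^1(\varPi_\tau)\to H^1(N_\tau)^{\varPi_\tau}$ is onto. The five-term sequence and \eqref{hopf} then show that
\[
H^d(G_\tau)\longrightarrow H^d(X_\tau)=\F[\T_\tau]^d
\]
is injective for $d=1,2$. Its image contains the image of $S^d(U^*)$, which is $\F[\A_\tau]^d$.

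Conversely, let $c=\sum_vf_vv$ represent a class from $H^d(G_\tau)$, and consider any member $A\oplus\F^\sigma$ of $\T_\tau$. By Theorem \ref{lannes}, restriction to this member is induced by a map $B(A\oplus\F^\sigma)\to X_\tau$, and that map is homotopic to $\iota$ on $B\F^\sigma$. The resulting homomorphism $A\oplus\F^\sigma\to G_\tau$ therefore factors through $A$. So the restriction of $c$ does not involve the coordinates of $\F^\sigma$, and agrees with the restriction of $f_1$. This holds on every member, whence $c=f_1$ in $\F[\T_\tau]$. The claim follows.

Now put $G_i=G_{\{i\}}$. For each nonempty chain $\tau$, the map $G_{\max\tau}\to G_\tau$ is an isomorphism by Lemma \ref{sametype}. For $i<j$ we may therefore define $G_i\to G_j$ by
\[
G_i\longrightarrow G_{\{i,j\}}\stackrel{\cong}{\longleftarrow}G_j.
\]
When $i<j<k$, the two resulting maps $G_i\to G_k$ agree after composition with the isomorphism $G_k\to G_{\{i,j,k\}}$. So they are equal.
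\end{proof}

\section{Words in Coxeter groups}\label{wo}

We now prepare the problem to be encoded. Proposition \ref{build} requires identities that hold in a discrete group, whereas Theorem \ref{recover} sees only finite $2$-quotients. We therefore need a problem whose positive instances hold discretely and whose negative instances fail in a finite $2$-group. Results of this kind go back to Gurevich \cite{gu}, Slobodskoi \cite{slo} and Kharlampovich \cite{kh}. We give a short derivation of the form that we use.

We fix disjoint recursively enumerable sets $N_+,N_-\subset\mathbb{N}$ which are \emph{recursively inseparable}; thus no recursive set contains $N_+$ and is disjoint from $N_-$. Commutators are written $[g,h]=ghg^{-1}h^{-1}$.

\begin{lem}\label{algebra}
There is a finitely presented associative $\F$-algebra $R$, augmented by sending its generators to zero, and a computable sequence of nonempty words $a_k$ in the generators, with the following properties. If $k\in N_+$, then $a_k=0$. If $k\in N_-$, then $a_k\notin\mathfrak m^n$ for some $n$, where $\mathfrak m$ is the augmentation ideal.
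\end{lem}
\begin{proof}
We take a deterministic Turing machine, with a tape that is infinite to the right, which halts in state $q_\pm$ on inputs from $N_\pm$. A configuration is written as a word $uqv{\dashv}$, where $q$ is the state and $\dashv$ is an end marker. The steps of the machine are rewriting rules of the forms
\[
qa\to bq',\qquad cqa\to q'cb,\qquad q{\dashv}\to q\square{\dashv},
\]
where $q\ne q_\pm$ and $\square$ is the blank symbol. No rule shortens a word, and at most one rule applies to a word containing exactly one state. Let $R$ be the algebra on this alphabet in which the two sides of each rule are equal, and $q_+=0$. Let $a_k$ be the initial configuration on input $k$. Then $a_k=0$ for $k\in N_+$.

For $k\in N_-$, the word $a_k$ rewrites to a terminal word $z$ containing $q_-$. Let $\varOmega$ be the set of all words that rewrite to $z$. By determinism, $\varOmega$ is closed under applying the rules in either direction. Its words do not contain $q_+$, and are no longer than $z$. So the indicator function of $\varOmega$ defines a linear functional on $R/\mathfrak m^{|z|+1}$ which is nonzero on $a_k$.
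\end{proof}

The Steinberg group $St_4(R)$ has generators $e_{ij}(a)$, for $a\in R$ and distinct $i,j\in\{1,2,3,4\}$. They are subject to the standard relations among elementary matrices, which include $[e_{ij}(a),e_{jl}(b)]=e_{il}(ab)$ for $i\ne l$. Krsti\'c and McCool \cite{krmc} proved that $St_4(R)$ is finitely presented whenever the ring $R$ is.

\begin{lem}\label{group}
There is a finitely presented group $J$, and a computable sequence of words $w_k$ in its generators, such that $w_k=1$ for $k\in N_+$, while $w_k$ has nontrivial image in some finite $2$-group for $k\in N_-$.
\end{lem}
\begin{proof}
Let $J$ be the kernel of $St_4(R)\to GL_4(R/\mathfrak m)$. It has finite index, so it is finitely presented. The commutator relation and Reidemeister rewriting express $e_{12}(a_k)$ effectively as a word $w_k$ in its generators. This element is trivial when $a_k=0$. When $a_k\notin\mathfrak m^n$, it survives in the kernel of $GL_4(R/\mathfrak m^n)\to GL_4(R/\mathfrak m)$, which is a finite $2$-group.
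\end{proof}

Arrangements describe only elements of order $2$, so we must rewrite this problem in terms of involutions.

\begin{lem}\label{real}
Every finite $2$-group embeds in one whose elements are all of the form $uv$, with $u^2=v^2=1$.
\end{lem}
\begin{proof}
By the theorems of Cayley and Sylow, it suffices to show that the property passes from $Q$ to $Q\wr C_2$. It is clear for elements of $Q\times Q$. Let $s$ generate $C_2$. An element $(a,b)s$ is conjugate to $(u,v)s$ whenever $ab=uv$, and we may choose $u^2=v^2=1$.
\end{proof}

\begin{prop}\label{coxeter}
There is a group $\varLambda=F\times F\times C_2^{\,e}$, where $F$ is a free product of finitely many copies of $C_2$, together with involutions $m_1,\dots,m_l\in\varLambda$ and a computable sequence of words $v_k$ in the Coxeter generators of $\varLambda$, such that the following hold for $M=\langle m_1,\dots,m_l\rangle$.
\begin{enumerate}
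\item The $m_j$ are linearly independent in $H_1(\varLambda;\F)$.
\item If $k\in N_+$, then $v_k\in M$.
\item If $k\in N_-$, then $\rho(v_k)\notin\rho(M)$ for some homomorphism $\rho$ from $\varLambda$ to a finite $2$-group.
\end{enumerate}
\end{prop}
\begin{proof}
We give $F$ two generating involutions for each generator of $J$, and two more, called $y_1$ and $y_2$. Replacing each generator of $J$ by the product of its two involutions, we regard the relators $r$ of $J$ and the words $w_k$ as elements of $F$. We give $C_2^{\,e}$ one basis element $s_{r,x}$ for every relator $r$ and every generator $x$ of $F$. The $m_j$ are the involutions
\[
(x,x,1)\quad\text{and}\quad(rxr^{-1},x,s_{r,x}),
\]
and $v_k=([[w_k,y_1],y_2],1,1)$. Statement (1) is immediate.

Let $N$ be the normal closure in $F$ of the commutators $[r,x]$. The subgroup $M$ contains the diagonal copy of $F$ and the elements $([r,x],1,s_{r,x})$. So for each $g\in N$ it contains some $(g,1,s)$, and hence it contains $([g,y_2],1,1)$. Every $r$ is central in $F/N$. If $k\in N_+$, then $w_k$ is a product of conjugates of the $r^{\pm1}$, so $[w_k,y_1]\in N$. This proves (2).

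If $k\in N_-$, then Lemmas \ref{group} and \ref{real} map the generators of $F$ other than $y_1,y_2$ to a finite $2$-group $Q$, in such a way that the relators die and $w_k$ does not. We embed $Q$ in $Q\wr C_2$, and this group in $Q'=(Q\wr C_2)\wr C_2$, as the first coordinate each time. We send $y_1$ and $y_2$ to the two new generators of order $2$. Then $[[w_k,y_1],y_2]$ is nontrivial in $Q'$. The induced map $\rho\colon\varLambda\to F\times F\to Q'\times Q'$ sends $M$ into the diagonal, but does not send $v_k$ there.
\end{proof}

\section{Mod 2 realisability}\label{mo}

In this section we construct patterns $P_k$ which express the condition $v_k\in M$. The idea is to adjoin an involution $t$ commuting with the $m_j$, and to require that $v_k$ also commute with $t$. Cohomology in degree $2$ limits the number of relations, so this last relation must follow from the others. The difficulty is to express conjugation by a prescribed word, since conjugate elements are indistinguishable in cohomology. The magic square resolves it.

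We begin with the two spaces that occur at the maximal elements of our diagrams. We write $g\cdot\beta$ for the action of $g\in\pi_1$ on a pointed homotopy class $\beta$.

\begin{exa}\label{top}
Let $U_0$ have a basis consisting of $\bar t$ and one vector $\bar x$ for each Coxeter generator $x$ of $\varLambda$. Let $\A_\omega$ consist of the subspaces spanned by sets of commuting generators, together with the planes $\langle\bar m_j,\bar t\rangle$.

The space $B\varLambda$ is a product of wedges of copies of $B$. Let $L$ be a wedge of $l$ copies of $B$, mapped to $B\varLambda$ by the $m_j$, and form the homotopy pushout
\[
Y=B\varLambda\cup_L(L\times B).
\]
By Proposition \ref{coxeter}(1), $H^*(B\varLambda)\to H^*(L)$ is onto. So $H^*(Y)$ is the fibre product of $H^*(B\varLambda)$ and $H^*(L\times B)$ over $H^*(L)$. It is generated in degree $1$ and detected on the members of $\A_\omega$, and therefore equals $\F[\A_\omega]$.

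Let $\beta_t\colon B\to Y$ be the inclusion of the last factor. Since $M$ is the image of $\pi_1L$ in $\varLambda$, the map $L\times B\to Y$ shows that
\begin{equation}\label{fixed}
g\cdot\beta_t=\beta_t\quad\text{for every $g\in M$.}
\end{equation}
\end{exa}

\begin{exa}\label{magic}
Let $\bar x,\bar y,\bar x',\bar y'$ be a basis of a four-dimensional space, with dual basis $\xi,\eta,\xi',\eta'$, and let $q=\xi\eta+\xi'\eta'$. Then $E=E_q$ is the central product of two dihedral groups of order $8$. We lift the basis to involutions $x,y,x',y'$, so that $(xy)^2=(x'y')^2=\varepsilon$, and put
\[
z=xyx,\quad a=xx',\quad b=y'y,\quad c=xy',\quad d=x'z,\quad f=ab=cd.
\]
Each of the six triples
\begin{equation}\label{square}
\begin{gathered}
(x,x',a),\quad(y',y,b),\quad(c,d,f),\\
(x,y',c),\quad(x',z,d),\quad(a,b,f)
\end{gathered}
\end{equation}
consists of the nontrivial elements of a Klein four-group. Their images are the rows and columns of the magic square, and span the six planes on which $q$ vanishes. We call this set of planes $\A_\mu$.

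The group $E$ has a real representation $\varDelta$ of dimension $4$, on which $\varepsilon$ acts as $-1$, and whose character vanishes off the centre. Quillen \cite{qu:ex} proved that $q,Sq^1q$ is a regular sequence, and that
\[
H^*(E)=\F[\xi,\eta,\xi',\eta']/(q,Sq^1q)\otimes\F[w_4(\varDelta)].
\]
The first factor is a complete intersection of dimension $2$ and multiplicity $6$, which maps onto $\F[\A_\mu]$. It has no embedded primes, and $\F[\A_\mu]$ has the same dimension and multiplicity, so the two are equal. By the Gysin sequence, the Borel construction $Z$ of the unit sphere $S^3\subset\varDelta$ has cohomology $\F[\A_\mu]$. Its fundamental group is $E$.

A point of $S^3$ fixed by a subgroup $A\le E$ gives a map $BA\to Z$. We make it pointed by choosing a path in $S^3$ to the basepoint, and the choice is immaterial up to homotopy. A noncentral involution $g$ fixes a circle, which is connected. It therefore determines a single pointed homotopy class $\beta_g\colon B\to Z$, and $h\cdot\beta_g=\beta_{hgh^{-1}}$. Each Klein group $A$ of \eqref{square} fixes two points, and either one gives a map $BA\to Z$ which restricts to $\beta_g$ for all nontrivial $g\in A$.
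\end{exa}

We now define the pattern $P_k$ in $U=U_0\oplus\langle\bar x',\bar y'\rangle$. Its minimal elements are called \emph{letters}. Each letter $e$ has a nonzero label $\bar e\in U$, and $\A_e=\{\langle\bar e\rangle\}$. Immediately above the letters lie elements of two kinds.
\begin{itemize}
\item A \emph{Klein element} $\kappa$ lies above three letters whose labels are the nonzero vectors of a plane $A$. We put $\A_\kappa=\{A\}$.
\item A \emph{dihedral element} $\delta=\delta(x,y,z)$ lies above three letters $x,y,z$ with $\bar x\ne\bar y=\bar z$. We put $\A_\delta=\{\langle\bar x\rangle,\langle\bar y\rangle\}$.
\end{itemize}

\begin{defn}\label{pk}
The pattern $P_k$ is constructed in four steps.
\begin{enumerate}
\item Take $t$ and the Coxeter generators of $\varLambda$ as letters. For each pair of distinct commuting generators, add a letter labelled by the sum of their labels, and a Klein element above all three.
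\item Write each of $m_1,\dots,m_l,v_k$ as a word $w=x_n\cdots x_1$ in the Coxeter generators, with $n\ge2$. For each $w$, add letters $t^w_1,\dots,t^w_{n-1}$ labelled by $\bar t$, and set $t^w_0=t^w_n=t$. Add dihedral elements $\delta(x_i,t^w_{i-1},t^w_i)$ for $1\le i\le n$.
\item Place an element $\omega$, carrying the arrangement $\A_\omega$, above everything constructed so far.
\item For each dihedral element $\delta=\delta(x,y,z)$, add seven new letters $x',y',a,b,c,d,f$, labelled as in Example \ref{magic}, and six Klein elements above the triples \eqref{square}. Place an element $\mu(\delta)$ above these and above $\delta$, and give it the corresponding arrangement $\A_\mu$.
\end{enumerate}
We write $\T_k$ for the total arrangement of $P_k$. It is computable from $k$.
\end{defn}

\begin{prop}\label{positive}
If $k\in N_+$, then $\F[\T_k]$ is realised by a CW-complex $X$ of finite type with $2\widetilde H^*(X;\Z)=0$.
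\end{prop}
\begin{proof}
We construct the diagram required by Proposition \ref{build}. We assign $B$ to each letter, and $BA$ to each Klein element, with the maps induced by inclusion. To $\delta(x,y,z)$ we assign $B\vee B$. The letters $x$ and $y$ map by the two inclusions $\beta_x$ and $\beta_y$, and $z$ maps by $x\cdot\beta_y$.

This defines the diagram on a poset whose nerve has dimension $1$. To extend it over a maximal element, it is enough to give pointed maps from the spaces beneath that element which are compatible up to pointed homotopy. Such maps extend over the pointed homotopy colimit, and we may then pass to its mapping cylinder.

At $\mu(\delta)$ we use the space $Z$ and the maps of Example \ref{magic}. We map $B\vee B$ by $\beta_x\vee\beta_y$, which is compatible with the letter $z$ because $x\cdot\beta_y=\beta_{xyx}$.

At $\omega$ we use the space $Y$. The generators of $\varLambda$ and the other elements added for them in step (1) map through $B\varLambda$. The letter $t^w_i$ maps by $(x_i\cdots x_1)\cdot\beta_t$. This is consistent with $t^w_n=t$, by \eqref{fixed}, because all the words $w$ lie in $M$. The dihedral element $\delta(x_i,t^w_{i-1},t^w_i)$ maps by the classes assigned to its first two letters, and is then compatible with the third.

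The labels define compatible homomorphisms from all the fundamental groups to $U$. They give a map from the pointed homotopy colimit of the diagram to $BU$. The required isomorphisms in cohomology hold by Examples \ref{top} and \ref{magic}.
\end{proof}

For the negative instances, suppose that $(G_i)$ is a $P_k$-diagram of pro-$2$ groups over $U$, with $G_i$ of type $\A_i$. By Lemma \ref{sametype}, each letter has the group $C_2$, and so determines an involution in every group above it. We denote these involutions by the letter itself. By the same lemma, the three letters beneath a Klein element commute, and each is the product of the other two.

\begin{lem}\label{odd}
For each dihedral element $\delta=\delta(x,y,z)$, there is an odd $2$-adic integer $\nu$ such that $z=(xy)^{2\nu}y$ in $G_\delta$.
\end{lem}
\begin{proof}
The involutions $x$ and $y$ generate the Frattini quotient $\langle\bar x,\bar y\rangle$ of $G_\delta$, so they generate $G_\delta$ topologically. The closed subgroup generated by $(xy)^2$ is normal, of index at most $4$, and lies in the kernel of $G_\delta\to U$. It therefore equals that kernel. Since $\bar z=\bar y$, we obtain $z=(xy)^{2\nu}y$ for some $\nu\in\Z_2$.

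We now pass to $G_{\mu(\delta)}$. The triples \eqref{square} give $xx'y'y=ab=f=cd=xy'x'z$, and hence $z=(x'y')^2y$. Thus
\[
(xy)^{2\nu}=(x'y')^2.
\]
The form $q$ vanishes on $\A_\mu$, so it is zero in $H^2(G_{\mu(\delta)})$, and the map from $G_{\mu(\delta)}$ to $\langle\bar x,\bar y,\bar x',\bar y'\rangle$ lifts to $E$. There the displayed equation becomes $\varepsilon^\nu=\varepsilon$. So $\nu$ is odd.
\end{proof}

Lemma \ref{odd} does not say that $z=xyx$. It does say so in every quotient that we need, because
\begin{equation}\label{conj}
(xy)^{2\nu}y=xyx\quad\text{whenever $x^2=y^2=(xy)^4=1$ and $\nu$ is odd.}
\end{equation}

\begin{prop}\label{negative}
If $k\in N_-$, then no $2$-profinite space realises $\F[\T_k]$.
\end{prop}
\begin{proof}
Suppose otherwise, and let $(G_i)$ be the diagram of Theorem \ref{recover}. For each word $w=x_n\cdots x_1$ of Definition \ref{pk}(2), Lemma \ref{odd} supplies odd exponents $\nu_1,\dots,\nu_n$. In the free pro-$2$ group on $t$ and the Coxeter generators, we define
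\[
\theta_0=t,\qquad\theta_i=(x_i\theta_{i-1})^{2\nu_i}\theta_{i-1},\qquad\theta(w)=\theta_n.
\]
Then $\theta_i$ maps to $t^w_i$ in $G_\omega$, so that $\theta(w)=t$ holds in $G_\omega$.

Let $\varGamma$ be the pro-$2$ group on the same generators, subject to the Coxeter relations of $\varLambda$ and to
\[
t^2=1,\qquad\theta(m_j)=t\quad(1\le j\le l).
\]
There is a homomorphism $\varGamma\to G_\omega$ over $U_0$, and we claim that it is an isomorphism. It is bijective on $H^1$, which is $U_0^*$ for both groups. Every class in $H^2(G_\omega)$ is represented by a quadratic form $q'$ on $U_0$. If this class dies in $H^2(\varGamma)$, then $\varGamma\to U_0$ lifts to $E_{q'}$. That group has exponent dividing $4$, so \eqref{conj} shows that $\theta(m_j)$ and $m_jtm_j^{-1}$ have the same image in it. The images of $m_j$ and $t$ are therefore commuting involutions, as are the images of commuting Coxeter generators. It follows that $q'$ vanishes on every member of $\A_\omega$, and so is zero in $H^2(G_\omega)$. Stallings's criterion proves the claim. We conclude that
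\begin{equation}\label{forced}
\theta(v_k)=t\quad\text{in $\varGamma$.}
\end{equation}

Now let $\rho\colon\varLambda\to Q$ be given by Proposition \ref{coxeter}(3). Let $N$ be the permutation module $\F[Q/\rho(M)]$. We map the Coxeter generators to the finite $2$-group $N\rtimes Q$ by $\rho$, and send $t$ to the basis vector of the identity coset. If $x^2=1$ and $y\in N$, then $(xy)^2\in N$, so $(xy)^4=1$. By \eqref{conj} and induction, $\theta(w)$ maps to the basis vector of the coset $\rho(w)\rho(M)$. The relations of $\varGamma$ are therefore satisfied, whereas \eqref{forced} is not. This is a contradiction.
\end{proof}

We can now state our main result.

\begin{thm}\label{main}
There is no algorithm which decides, given an arrangement $\A$ in $\F^n$, whether $\F[\A]$ is the mod~$2$ cohomology algebra of a space. The same holds if the space is required to be a CW-complex of finite type, or is allowed to be $2$-profinite.
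\end{thm}
\begin{proof}
In each case, Propositions \ref{positive} and \ref{negative} show that the set of $k$ for which $\F[\T_k]$ is realisable contains $N_+$ and is disjoint from $N_-$. So it is not recursive.
\end{proof}

Since the Steenrod operations on $\F[\A]$ are determined by the product, the realisation problem for finitely presented unstable algebras is also undecidable.

\begin{cor}\label{zfc}
If {\rm ZFC} is consistent, then there is an arrangement $\A$ for which the realisability of $\F[\A]$ can be neither proved nor refuted in {\rm ZFC}.
\end{cor}
\begin{proof}
A true statement $k\in N_\pm$ is provable, and so is its consequence for $\T_k$. If the realisability of every $\F[\T_k]$ were provable or refutable, then a search through proofs would separate $N_+$ from $N_-$ recursively.
\end{proof}

\section{Integral and simply connected realisability}\label{in}

Our last section transfers Theorem \ref{main} to two other classical forms of Steenrod's problem. Throughout, $H$ denotes $\F[\T_k]$, and $\xi_1,\dots,\xi_n$ is a basis of $V^*=H^1$. Elimination theory computes a presentation of $H$, and of any subalgebra of a finitely presented commutative $\F$-algebra for which finitely many generators are given.

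We start with integral coefficients. By \eqref{total}, the complex $(H,Sq^1)$ is the direct sum of $H^*(BU)$ and of complexes having $\widetilde H^*(B)$ as a tensor factor. So it is exact in positive degrees. Let $H_\Z$ be the graded ring which is $\Z$ in degree $0$ and $Sq^1H$ in positive degrees. It is generated by the images under $Sq^1$ of the squarefree monomials in the $\xi_i$, and we can compute a finite presentation of it from $k$.

\begin{lem}\label{reduce}
If $H^*(X;\Z)\cong H_\Z$, then $H^*(X)\cong H$.
\end{lem}
\begin{proof}
We use the Bockstein exact sequence. It shows that reduction mod $2$ is injective on $H_\Z^d$ for $d>0$, and that
\[
\dim H^d(X)=\dim H^d_\Z+\dim H^{d+1}_\Z=\dim H^d.
\]
It also identifies $H^1(X)$ with $H^2_\Z$, which has basis $\xi_1^2,\dots,\xi_n^2$. Let $\phi\colon S(V^*)\to H^*(X)$ send $\xi_i$ to the class whose integral Bockstein is $\xi_i^2$. Then $\phi(g)^2$ is the reduction of $g^2\in H_\Z$, for every form $g$ of positive degree. If $\phi(g)=0$, it follows that $g^2=0$ in $H$, and hence that $g=0$ in $H$. So the image of $\phi$ maps onto $H$, and the dimension count completes the proof.
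\end{proof}

\begin{thm}\label{integral}
There is no algorithm which decides whether a finitely presented graded commutative ring is the integral cohomology ring of a space.
\end{thm}
\begin{proof}
For $k\in N_+$, the space of Proposition \ref{positive} has $2\widetilde H^*(X;\Z)=0$, so its integral cohomology ring is $H_\Z$. For $k\in N_-$, Lemma \ref{reduce} and Proposition \ref{negative} show that $H_\Z$ is not realisable.
\end{proof}

Our argument relies on fundamental groups, but they are the fundamental groups of function spaces. We may therefore make the realising space itself simply connected. Let $\lambda_1,\lambda_2$ and $\eta_1,\dots,\eta_n$ have degree $2$, and define $H'$ to be the fibre product of
\begin{equation}\label{fibre}
\F[\eta,\lambda]/(\lambda_1\lambda_2)\longrightarrow H[\lambda]/(\lambda_1\lambda_2)\longleftarrow H[\lambda],
\end{equation}
where $\eta_i$ maps to $\xi_i^2$. Additively, $H'$ is the sum of $\F[\eta,\lambda]/(\lambda_1\lambda_2)$ and $\lambda_1\lambda_2H[\lambda]$. It vanishes in degrees $1$ and $3$, and has no nilpotent elements. It is generated by the $\eta_i$, the $\lambda_j$, and the products of $\lambda_1\lambda_2$ with squarefree monomials in the $\xi_i$. So it too has a computable finite presentation.

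\begin{lem}\label{descend}
If a space realises $H'$, then a $2$-profinite space realises $H$.
\end{lem}
\begin{proof}
Let $X'$ be the $2$-profinite completion of a realisation of $H'$. Since $H'$ vanishes in degree $3$, the total Steenrod square is $h\mapsto h+h^2$ in degree $2$. The square of any element of $H'$ is a polynomial in classes of degree $2$. The identity $(Sq\,h)^2=Sq(h^2)$ and the absence of nilpotents then determine all the operations. They must be those for which \eqref{fibre} is a diagram of unstable algebras, with $\F[\eta]$ and $\F[\lambda]$ regarded as the cohomology of products of copies of $\CP$.

We define $f\colon H'\to H[\lambda]\to H^*(B)$ by sending each $\xi_i$ to zero, and both $\lambda_j$ to the nonzero class of degree $2$. The functor $T_{C_2}$ preserves the fibre product \eqref{fibre}. As $f(\lambda_1\lambda_2)\ne0$, the morphism $f$ factors through neither of the first two algebras there, and it factors uniquely through the third. By Lemma \ref{central}, and the equivalence of each component of $\map(B,\CP)$ with $\CP$, we obtain
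\[
T_{C_2}(H';f)\cong T_{C_2}(H;0)\otimes T_{C_2}(\F[\lambda];f)\cong H[\lambda].
\]
So a component $X''$ of $\map(B,X')$ realises $H[\lambda]$.

Since $H^3(X')=0$, the classes $\lambda_j$ lift compatibly to $H^2(X';\Z/2^r)$ for all $r$. Composing with evaluation, we obtain a map from $X''$ to the system $\{K((\Z/2^r)^2,2)\}_r$, whose cohomology is $\F[\lambda]$. The algebra $H[\lambda]$ is free over $\F[\lambda]$. The Eilenberg-Moore spectral sequence, formed levelwise and passed to the colimit, therefore shows that the fibre of this map has cohomology $H$.
\end{proof}

\begin{thm}\label{simply}
There is no algorithm which decides whether a finitely presented graded commutative $\F$-algebra is the mod~$2$ cohomology algebra of a simply connected space.
\end{thm}
\begin{proof}
For $k\in N_-$, no space realises $H'$, by Lemma \ref{descend} and Proposition \ref{negative}. For $k\in N_+$, let $X$ be the space of Proposition \ref{positive}, and map it to $(\CP)^n$ by the integral Bocksteins of the $\xi_i$. The homotopy pushout of
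\[
(\CP)^n\times(\CP\vee\CP)\longleftarrow X\times(\CP\vee\CP)\longrightarrow X\times\CP\times\CP
\]
is simply connected by van Kampen's theorem. The right-hand map is onto in cohomology, so the Mayer-Vietoris sequence shows that the pushout realises $H'$.
\end{proof}

\begin{rem}
The algebras $H$, $H_\Z$ and $H'$ are nonzero in infinitely many degrees, as the use of the $T$-functor requires, and the magic square is special to the prime $2$. Our arguments do not settle the decidability of Steenrod's problem for finite-dimensional algebras, for odd primes, or for the integral cohomology of simply connected spaces.
\end{rem}

\end{document}
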